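\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\mathbf{e}}
\newcommand{\xa}{\xi_{\mathrm a}}
\newcommand{\xb}{\xi_{\mathrm b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An unconditional scaling relation for directed polymers in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

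\begin{abstract}
We consider directed polymers in an i.i.d.\ environment on $\Z^d$, in any dimension and at any temperature, including zero. Let $\chi$ be the growth exponent of the standard deviation of the free energy in the diagonal direction. Assuming only a tail bound on the weights, we prove that the free energy is concentrated on the scale $n^{\chi+o(1)}$, that its non-random fluctuations have exponent $\chi$, and that the transversal fluctuations of the path are governed by the distance at which the limiting free energy increases by $n^\chi$. When the limiting free energy has a curvature exponent $\kappa$, this yields $\chi=\kappa\xi-(\kappa-1)$, without the hypotheses on the existence of $\chi$ and $\xi$ made by Auffinger and Damron.
\end{abstract}

\section{Introduction}

We study directed polymers on $\Z^d$, $d\ge2$. Each nearest neighbor edge $e$ carries a real weight $\tau_e$. Throughout, the weights are independent, have a common non-degenerate law, and satisfy
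\begin{equation}\label{eq:tail}
\E\exp(|\tau_e|^\alpha)<\infty\quad\text{for some }\alpha>0 .
\end{equation}
A path is directed if each of its steps increases one coordinate by one, and its weight is $\tau(\gamma)=\sum_{e\in\gamma}\tau_e$. Fix $\beta\in(0,\infty]$. The free energy of a finite set $\Gamma$ of directed paths is
\[
F(\Gamma)=-\frac1\beta\log\sum_{\gamma\in\Gamma}e^{-\beta\tau(\gamma)}\quad(\beta<\infty),\qquad F(\Gamma)=\min_{\gamma\in\Gamma}\tau(\gamma)\quad(\beta=\infty),
\]
with $F(\varnothing)=+\infty$. We write $F(u,v)$ when $\Gamma$ consists of all directed paths from $u$ to $v$. Let $\de=(1,\dots,1)$, and let $\mu_n$ be the probability measure on directed paths from $0$ to $n\de$ that is proportional to $e^{-\beta\tau(\gamma)}$. For $\beta=\infty$, which is last-passage percolation with weights $-\tau_e$, we take $\mu_n$ uniform on the minimizers.

Three exponents describe this model: $\chi$ for the fluctuations of $F(0,n\de)$, $\xi$ for the distance of the path from the diagonal, and $\kappa$ for the curvature of the limiting free energy. They are predicted to satisfy
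\begin{equation}\label{eq:relation}
\chi=\kappa\xi-(\kappa-1).
\end{equation}
With the expected value $\kappa=2$, this is the KPZ relation $\chi=2\xi-1$ \cite{KPZ}.

Outside exactly solvable cases such as \cite{Joh,Sep}, the known lattice results are conditional. One inequality goes back to Newman and Piza \cite{NP,Piza}. Chatterjee \cite{Cha} proved the relation in first-passage percolation, assuming that the exponents exist in a strong sense. Auffinger and Damron simplified his proof \cite{AD14} and obtained \eqref{eq:relation} for polymers \cite{AD13}. The main hypothesis in the last three papers is that the exponent of the variance is also an exponent of exponential concentration. Alexander \cite{Ale24} has finer estimates under a related hypothesis. The preprint of Basu, Sidoravicius and Sly \cite{BSS23} dispenses with it, and gives the relation up to constants, for planar models that are rotationally invariant. Armstrong and Bou-Rabee \cite{AB} prove $\chi<1/2$ for rotationally invariant models in every dimension. Both works use that the limit shape is a ball. On $\Z^2$, strict convexity and differentiability have recently been announced for some zero temperature models \cite{OAI,JRS}, but these results give no curvature bound.

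Here we prove concentration at the exponent of the variance for the lattice polymer, in every dimension and with no information on the limit shape. We deduce a form of the scaling relation that needs no unproved hypothesis.

The limiting free energy is
\[
f(x)=\lim_{n\to\infty}n^{-1}\E F(0,\lfloor nx\rfloor),\qquad x\in\R^d_+ .
\]
We use only the standard consequences of subadditivity (see \cite{Mar} and \cite[Proposition~1.1]{AD13}): $f$ is finite, positively homogeneous, subadditive and invariant under permutations of the coordinates, and $f(x)\le\E F(0,x)$ for $x\in\Z^d_+$. In \cite{AD13} a multiple of $|x|_1$ is added to $F(0,x)$, which changes nothing below.

\subsection{Exponents and main results}

Write $|\cdot|$ for the Euclidean norm. For $t>0$ and $z\perp\de$ with $t\de+z\in\R^d_+$, put
\[
g(t,z)=f(t\de+z)-tf(\de).
\]
By convexity and symmetry, $g\ge0$, and $g(t,\cdot)$ is nondecreasing along rays from $0$. The largest displacement available in time $t$ for a price $b>0$ is
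\[
W(t,b)=\sup\{|z|:g(t,z)\le b\}.
\]

\begin{definition}
The lower and upper curvature exponents are
\[
\kappa_-=\liminf_{z\to0}\frac{\log g(1,z)}{\log|z|},\qquad \kappa_+=\limsup_{z\to0}\frac{\log g(1,z)}{\log|z|},
\]
where the ratio is $+\infty$ if $g(1,z)=0$. By convexity, $1\le\kappa_-\le\kappa_+\le\infty$.
\end{definition}

\begin{definition}
Let $D=D(\gamma)$ be the largest distance from a vertex of $\gamma$ to the line $\R\de$. The exponent $\xa$ is the infimum of the $\zeta$ for which there are $\delta,\delta'>0$ with
\[
\Pro\big(\mu_n(D\ge n^\zeta)>n^{-1-\delta'}\big)\le e^{-n^\delta}\quad\text{for all large }n.
\]
The exponent $\xb$ is the infimum of the $\zeta$ for which $\mu_n(D\ge n^\zeta)\to0$ in probability.
\end{definition}

These are the transversal exponents of \cite{AD13}, and $\xb\le\xa$.

\begin{definition}
With $\sigma(n)^2=\Var F(0,n\de)$, the fluctuation exponent is
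\begin{equation}\label{eq:chi}
\chi=\limsup_{n\to\infty}\frac{\log(1+\sigma(n))}{\log n}.
\end{equation}
\end{definition}

Resampling one of the $dn$ layers of edges between $0$ and $n\de$ changes $F(0,n\de)$ by at most the largest change of a weight in $[0,n]^d$. The Efron--Stein inequality therefore gives $\sigma(n)^2\le Cn(\log n)^{2/\alpha}$ for $n\ge2$, so $0\le\chi\le1/2$.

Our first result says that the variance alone determines the scale of concentration and the rate of convergence of the mean.

\begin{theorem}\label{thm:conc}
For every $\e>0$ there is $\delta>0$ such that for all large $n$,
\begin{equation}\label{eq:conc}
\Pro\big(|F(0,n\de)-nf(\de)|>n^{\chi+\e}\big)\le e^{-n^\delta}.
\end{equation}
Moreover,
\begin{equation}\label{eq:nonrandom}
\limsup_{n\to\infty}\frac{\log\big(1+\E F(0,n\de)-nf(\de)\big)}{\log n}=\chi .
\end{equation}
\end{theorem}

The second is the scaling relation in a form that does not mention curvature. In the case $\chi=0$ we use the condition
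\begin{equation}\label{eq:nondeg}
\beta<\infty\qquad\text{or}\qquad f(\de)>d\,\operatorname{ess\,inf}\tau_e ,
\end{equation}
which only excludes zero temperature models where $f(\de)$ takes the least value that the weights allow.

\begin{theorem}\label{thm:main}
Let $w(n)=W(n,n^\chi)$ and $\e>0$.
\begin{enumerate}
\item There is $\delta>0$ such that $\E\mu_n\big(D>n^{\e}w(n)\big)\le e^{-n^\delta}$ for all large $n$.
\item If $\chi>0$, there is $\delta>0$ such that $\E\mu_n\big(D\le n^{-\e}w(n)\big)\le e^{-n^\delta}$ for infinitely many $n$. If the $\limsup$ in \eqref{eq:chi} is a limit, this holds for all large $n$.
\item If $\chi=0$ and \eqref{eq:nondeg} holds, then for every $\delta>0$ and all large $n$,
\[
\Pro\Big(\mu_n\big(D\le n^{-\e}w(n)\big)\le1/2\Big)\ge e^{-n^\delta}.
\]
\end{enumerate}
\end{theorem}

In terms of exponents, this reads as follows.

\begin{theorem}\label{thm:exp}
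Suppose that $\chi>0$ or that \eqref{eq:nondeg} holds. Then
\begin{equation}\label{eq:sandwich}
1-\frac{1-\chi}{\kappa_-}\le\xa\le1-\frac{1-\chi}{\kappa_+},
\end{equation}
and if $\chi>0$ the same bounds hold for $\xb$. In particular, if $\kappa_-=\kappa_+=\kappa<\infty$, then
\[
\chi=\kappa\xa-(\kappa-1),
\]
and $\xa=\xb$ whenever $\chi>0$.
\end{theorem}

\begin{corollary}\label{cor:plane}
Let $d=2$, $\beta<\infty$ and $\tau_e\ge0$. Then $\chi\ge1/(2\kappa_++1)$. In particular, if $\kappa_-=\kappa_+=2$, then $\xa=\xb=:\xi$ and $\chi=2\xi-1\ge1/5$.
\end{corollary}

Some comments on these statements are in order.

\begin{remark}
Theorem~1.1 of \cite{AD13} has three hypotheses: $C_1|z|^\kappa\le g(1,z)\le C_2|z|^\kappa$ near $0$, $\xa=\xb$, and $\chi_{\mathrm a}=\chi_{\mathrm b}$. Here $\chi_{\mathrm b}$ is the lower growth exponent of $\sigma(n)$, and $\chi_{\mathrm a}$ is an exponent of exponential concentration, uniform over all directions, whose finiteness implies \eqref{eq:tail}. Theorem~\ref{thm:exp} removes the last two hypotheses and weakens the first, and Theorem~\ref{thm:main} needs none of them.

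The third hypothesis is more restrictive than it appears. Along a coordinate axis $F$ is a sum of i.i.d.\ variables, so $\chi_{\mathrm b}\le\chi\le1/2\le\chi_{\mathrm a}$. Thus $\chi_{\mathrm a}=\chi_{\mathrm b}$ forces $\chi=1/2$, whereas the value expected for $d=2$ is $1/3$.
\end{remark}

\begin{remark}
In a direction of curvature in the plane, the method of \cite{NP,Piza} gives the lower bound $1/8$ for the exponent of the standard deviation. The value $1/5$ is what that method gives once concentration at this exponent is known.
\end{remark}

\begin{remark}
We do not prove that $\kappa_\pm=2$, or that \eqref{eq:chi} is a limit. When $\chi=0$, our lower bound concerns $\xa$ and not $\xb$. The proof uses permutation symmetry, and we claim nothing for other directions.
\end{remark}

The main work is in Section~\ref{sec:conc}, where we show that any concentration exponent larger than $\chi$ can be lowered. The variance bound first shows that travel parallel to $\de$ is cheap. A path may then ignore any slab of the environment by crossing it in that direction. With this freedom it can imitate, inside a typical environment, a good path from a rare one. This replaces the use of curvature. Sections~\ref{sec:lower} and~\ref{sec:upper} prove the two halves of the scaling relation. Appendix~\ref{app:mean} contains the proofs of \eqref{eq:nonrandom} and Corollary~\ref{cor:plane}, and Appendix~\ref{app:alex} proves a lemma that passes from a finite scale to $f$.

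\section{Proof of the concentration bound}\label{sec:conc}

\subsection{Notation and admissible exponents}

Constants $c,C>0$ may depend on $d$, $\beta$, the law of $\tau_e$ and any exponents already fixed. The integer $n$ is always large.

Let $\Lambda=\{z\in\Z^d:z\cdot\de=0\}$. For $t\in\Z$ and $z\in\Lambda$, the vertex $t\de+z$ has \emph{time} $t$ and \emph{position} $z$, so one unit of time is $d$ steps. For integers $s\le t$ and $y,z\in\Lambda$, define the \emph{cost}
\[
G_{s,t}(y,z)=F(s\de+y,t\de+z)-(t-s)f(\de),\qquad G_t(z)=G_{0,t}(0,z).
\]
It is finite if $|z-y|\le t-s$ and infinite if $|z-y|>d(t-s)$. Its law is that of $G_{t-s}(z-y)$ and is invariant under permutations of the coordinates. Costs over non-overlapping time intervals are independent. For finite costs, $\E G_t(z)\ge g(t,z)\ge0$. Concatenating paths gives
\begin{equation}\label{eq:sub}
G_{r,t}(x,z)\le G_{r,s}(x,y)+G_{s,t}(y,z).
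\end{equation}
In the other direction,
\begin{equation}\label{eq:union}
F(\Gamma_1\cup\dots\cup\Gamma_j)\ge\min_iF(\Gamma_i)-\beta^{-1}\log j .
\end{equation}
Let $0=t_0\le\dots\le t_k=t$ have spacings at most $m$, where $m\ge2$. A path from $0$ has at most $(dm+1)^{dk}$ possible lists of positions at these times. So if $G_t(z)<\infty$, there is a \emph{skeleton} $0=z_0,z_1,\dots,z_k=z$ with
\begin{equation}\label{eq:skel}
\sum_{i=1}^kG_{t_{i-1},t_i}(z_{i-1},z_i)\le G_t(z)+Ck\log m .
\end{equation}
The same holds when all paths are restricted to a given set of vertices.

Events indexed by $n$, and possibly by other parameters, hold \emph{with overwhelming probability} (w.o.p.) if for some $\delta>0$ and all large $n$ each of them has probability at least $1-e^{-n^\delta}$. This notion is unchanged if $n$ is replaced by a fixed power of $n$, and it is preserved by intersections of polynomially many events. In particular, a bound that holds w.o.p.\ holds simultaneously for all starting points in a box of polynomial size.

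Every finite cost of duration $t\ge1$, restricted or not, is bounded in absolute value by $Ct(1+\max|\tau_e|)$, the maximum being over a box of side $dt$. By \eqref{eq:tail}, this bound has $L^q$ norm at most $C_qt^2$ for every $q$. Hence the complement of an event that holds w.o.p.\ contributes $o(1)$ to every moment considered below. Also, for each $\e>0$, w.o.p.
\begin{equation}\label{eq:crude}
|G_t(z)|\le tn^\e\quad\text{for all $t\le n$ and all $z$ of finite cost.}
\end{equation}

The function $W$ is homogeneous of degree one, and $0<W(t,b)\le dt$. It is nondecreasing in $b$, and also in $t$, because $g(t+s,z)\le g(t,z)$ by subadditivity. Therefore
\begin{equation}\label{eq:W}
\min(\lambda,\lambda')\,W(t,b)\le W(\lambda t,\lambda'b)\le\max(\lambda,\lambda')\,W(t,b)\qquad(\lambda,\lambda'>0).
\end{equation}
This is the only regularity of $W$ that we need. Put
\[
w_\theta(t)=W(t,t^\theta),\qquad p_\theta(t)=t^\theta/w_\theta(t).
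\]
For $0\le\theta'\le\theta\le1$ and $1\le s\le t$, \eqref{eq:W} gives
\begin{equation}\label{eq:w}
(t/s)^\theta\le\frac{w_\theta(t)}{w_\theta(s)}\le t/s,\qquad 1\le\frac{w_\theta(t)}{w_{\theta'}(t)}\le t^{\theta-\theta'}.
\end{equation}
Thus $w_\theta(t)\ge ct^\theta$, and $p_\theta(t)$ is bounded, nonincreasing in $t$ and nondecreasing in $\theta$.

\begin{definition}
A number $\theta\in(0,1]$ is \emph{admissible} if for every $\e>0$, w.o.p.,
\begin{align}
G_n(z)&\le n^{\theta+\e}&&\text{for all $z\in\Lambda$ with }|z|\le n^{-\e}w_\theta(n),\tag{U}\label{U}\\
G_n(z)&\ge n^{-\e}p_\theta(n)|z|-n^{\theta+\e}&&\text{for all }z\in\Lambda.\tag{L}\label{L}
\end{align}
\end{definition}

If $\theta$ is admissible and $\e>0$, then w.o.p., for all $t\le n$ and $z\in\Lambda$,
\begin{equation}\label{eq:unif}
G_t(0)\le n^{\theta+\e},\qquad G_t(z)\ge n^{-\e}p_\theta(n)|z|-n^{\theta+\e}.
\end{equation}
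For $t\ge n^{\theta/2}$ this follows from the definition and the monotonicity of $p_\theta$. For smaller $t$ it follows from \eqref{eq:crude}.

\begin{proposition}\label{prop:adm}
Every positive $\theta\in[\chi,1]$ is admissible.
\end{proposition}

Taking $z=0$ and $\theta$ close to $\chi$ gives \eqref{eq:conc}. The rest of this section proves the proposition. We will use the following lemma, proved in Appendix~\ref{app:alex}.

\begin{lemma}\label{lem:alex}
There are constants $K,C$ such that the following holds for large $n$. If $0\le\lambda\le n^2$, $|B|\le n^2$ and
\[
\Pro\big(G_n(z)\ge\lambda|z|+B\text{ for all }z\in\Lambda\big)\ge1-n^{-K},
\]
then $g(n,z)\ge\lambda|z|+B-C\log n$ for all $z\perp\de$ with $n\de+z\in\R^d_+$.
\end{lemma}

\subsection{Travel along the diagonal is cheap}

The next lemma is the only place in this section where the variance enters. Improving a fluctuation bound by discretizing the endpoints of slab crossings is also a feature of \cite{BSS23,AB}. The device of stepping back from the endpoints appears in \cite{BSS14}.

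\begin{lemma}\label{lem:diag}
If $\theta>\chi$ is admissible, there is $\theta_1\in(0,\theta)$ such that w.o.p., for all $t\le n$ and $z\in\Lambda$,
\[
G_t(0)\le n^{\theta_1}\qquad\text{and}\qquad G_t(z)\ge-n^{\theta_1}.
\]
\end{lemma}

\begin{proof}
Fix
\[
\zeta=\frac{\theta-\chi}3,\qquad\eta=\frac{\zeta}{6d^2},\qquad\rho=\frac{\theta\eta}2,\qquad\e=\frac{\theta\rho}{10}.
\]
Let $h=\E G_{dn}(0)$, so that $0\le h\le n^{\theta+\e}$ by \eqref{U}, and let $B=(h-n^{\theta-\zeta})/d$. Since $\chi<\theta-2\zeta$, Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
\Pro\big(|G_{dn}(0)-h|>n^{\theta-\zeta}\big)\le n^{-2\zeta}.
\end{equation}
The $d$ cyclic shifts of any $z\in\Lambda$ sum to zero. By \eqref{eq:sub}, $G_{dn}(0)$ is therefore at most a sum of $d$ independent copies of $G_n(z)$. Hence
\begin{equation}\label{eq:onepoint}
\Pro(G_n(z)<B)\le\Pro(G_{dn}(0)<dB)^{1/d}\le n^{-2\zeta/d}\quad\text{for all }z\in\Lambda .
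\end{equation}

Let $s=\lfloor n^{1-\eta}\rfloor$ and $m=n-2s$. We claim that w.o.p.
\begin{equation}\label{eq:claim}
G_t(z)\ge\lfloor t/m\rfloor B-n^{\theta+3\e}\quad\text{for all }t\le n^{1+\rho},\ z\in\Lambda .
\end{equation}
Let $Q=\{y\in\Lambda:|y|\le n^\eta w_\theta(n)\}$. Let $Q'$ be a maximal subset of $Q$ whose mutual distances exceed $n^{-2\eta}w_\theta(n)$, so that $\#Q'\le Cn^{3\eta(d-1)}$. Call an index $1\le i\le2n^\rho$ \emph{bad} if
\[
G_{(i-1)m-s,\,im+s}(y,y')<B\quad\text{for some }y,y'\in Q'.
\]
The time interval here has length $n$. By \eqref{eq:onepoint}, an index is bad with probability at most $Cn^{6\eta(d-1)-2\zeta/d}\le n^{-\zeta/d}$. Indices of equal parity are bad independently, so the probability that $j$ of a given parity are bad is at most $(2n^{\rho-\zeta/d})^j\le2^{-j}$. Thus w.o.p.\ there are at most $2n^\e$ bad indices.

By \eqref{eq:w}, $s^{-\rho}w_\theta(s)\ge n^{-2\eta}w_\theta(n)$, and also $s^{\theta+\rho}\le n^{\theta-\rho}$. So by \eqref{U} at scale $s$, w.o.p.\ every move of duration $s$ and displacement at most $n^{-2\eta}w_\theta(n)$ in the region considered costs at most $n^{\theta-\rho}$. Assume these events, as well as \eqref{eq:unif} for all starting points in this region.

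Let $t\le n^{1+\rho}$ and $k=\lfloor t/m\rfloor\le2n^\rho$, and let $z$ have finite cost. Take a skeleton $(z_i)$ at the times $0,m,\dots,km,t$. If it leaves $Q$, then by \eqref{eq:unif} its $k+1$ costs sum to at least
\[
n^{\theta+\eta-\e}-(k+1)n^{\theta+\e}\ge kB,
\]
because $\eta>\rho+2\e$. Suppose instead that it stays in $Q$. If $i\le k$ is not bad, apply \eqref{eq:sub} with the points $y,y'\in Q'$ nearest to $z_{i-1},z_i$ to get
\[
G_{(i-1)m,im}(z_{i-1},z_i)\ge B-2n^{\theta-\rho}.
\]
If $i$ is bad, this cost is at least $-n^{\theta+\e}\ge B-2n^{\theta+\e}$. The last piece costs at least $-n^{\theta+\e}$. The sum is then at least $kB-Cn^{\theta+2\e}$. The error in \eqref{eq:skel} is $O(n^\rho\log n)=o(n^\theta)$, so \eqref{eq:claim} follows.

Since $B\ge-n^{\theta-\zeta}$ and $\rho<\zeta$, \eqref{eq:claim} gives $G_t(z)\ge-2n^{\theta+3\e}$ for $t\le n^{1+\rho}$. Next apply Lemma~\ref{lem:alex} to \eqref{eq:claim} at scale $t=\lfloor n^\rho\rfloor m$, with $\lambda=0$. As $g(t,0)=0$, we get $\lfloor n^\rho\rfloor B\le2n^{\theta+3\e}$, and so
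\[
h\le Cn^{\theta+3\e-\rho}.
\]
For $t\le n^{1+\rho}$, \eqref{eq:sub} bounds $G_t(0)$ by a sum of at most $n^\rho$ independent copies of $G_{dn}(0)$ and one shorter diagonal cost. W.o.p.\ each term is at most $n^{\theta+\e}$. By \eqref{eq:cheb}, w.o.p.\ at most $n^\e$ of the copies exceed $h+n^{\theta-\zeta}$. Hence $G_t(0)\le Cn^{\theta+3\e}$ for $t\le n^{1+\rho}$. The lemma follows with $\theta_1=(\theta+4\e)/(1+\rho)<\theta$.
\end{proof}

\subsection{An embedding inequality}

Let $X=(X_1,X_2,\dots)$ be i.i.d.\ with law $\nu$ on a Polish space $S$, and fix an integer $L\ge4$. We say that $\omega\in S^k$ \emph{embeds in $X$ with $j$ gaps} if an initial segment of $\{1,2,\dots\}$ can be cut into consecutive intervals $I_1,\dots,I_k$ of the following two kinds:
\begin{itemize}
\item $j$ of them, the gaps, have $L$ elements;
\item every other $I_i$ has four elements, and $X_l=\omega_i$ for some $l\in I_i$.
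\end{itemize}
For a nonempty compact $\cA\subset S^k$, let $J_\cA(X)$ be the least $j$ such that some $\omega\in\cA$ embeds with $j$ gaps. Then $J_\cA\le k$. Projections of $\cA$ are compact, so the sets $\{J_\cA\le j\}$ are closed.

\begin{lemma}\label{lem:embed}
If $\cA\subset S^k$ is compact and $\nu^k(\cA)>0$, then $\E\,2^{J_\cA(X)}\le1/\nu^k(\cA)$.
\end{lemma}

The statement and the induction are modeled on Talagrand's control by several points \cite[Section~3.1]{Tal}. There one sample is covered by several points of the set, while here one point of the set is covered by several samples. The lemma is also close in spirit to the sprinkling arguments of \cite{ALWZ,PP}.

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. For $x\in S$, let $\cA_x\subset S^{k-1}$ be the section of $\cA$ with first coordinate $x$. Put
\[
R(x)=\nu^{k-1}(\cA_x)/\nu^k(\cA),\qquad M=\max_{l\le4}R(X_l),
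\]
so that $\int R\,d\nu=1$. If $\cA_x\ne\varnothing$, making $I_1$ a gap shows that $J_\cA(X)\le1+J_{\cA_x}(X_{L+1},\dots)$. If moreover $x\in\{X_1,\dots,X_4\}$, then $J_\cA(X)\le J_{\cA_x}(X_5,\dots)$. Both shifted sequences are independent of $X_1,\dots,X_4$. By the induction hypothesis,
\[
\nu^k(\cA)\,\E\big[2^{J_\cA}\mid X_1,\dots,X_4\big]\le\min\Big(\frac1M,\frac2{\sup R}\Big).
\]
If $\sup R\ge2$ we are done. Otherwise $0\le M\le2$, and since $\sup R\ge1$ the right side is at most
\[
\min(1/M,2)\le1-\tfrac12(M-1)_++2(1-M)_+ .
\]
Let $u=\int(R-1)_+\,d\nu=\int(1-R)_+\,d\nu$ and $q=\nu(R\le1)$. The event that exactly one $R(X_l)$ exceeds $1$ gives $\E(M-1)_+\ge4uq^3$. On the other hand,
\[
\E(1-M)_+\le\E\big[(1-R(X_1))_+\,;\,R(X_2),R(X_3),R(X_4)\le1\big]=uq^3 .
\]
Hence $\E\min(1/M,2)\le1$.
\end{proof}

\subsection{From rare environments to typical ones}

We now show that a move which is cheap with probability $e^{-n^\delta}$ is almost as cheap w.o.p., provided slightly more time is allowed.

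\begin{lemma}\label{lem:transfer}
Let $\theta>\chi$ be admissible, and let $\theta_1$ be as in Lemma~\ref{lem:diag}. There is $\theta_0\in(\theta_1,\theta)$ such that for every small $\e>0$ there is $\delta>0$ with the following property for all large $n$. If $t\le n$, $z\in\Lambda$, $n^{\theta_0}\le A\le n^{\theta+\e}$ and
\[
\Pro(G_t(z)\le A)\ge e^{-n^\delta},
\]
then
\[
\Pro\big(G_N(z)>n^{8\e}A\big)\le e^{-n^\delta}\quad\text{for all integers }N\in[n^{1+6\e},n^{1+7\e}].
\]
\end{lemma}

\begin{proof}
Let $\rho=\min\{(\theta-\theta_1)/2,\theta/4\}$ and $\theta_0=(1-\rho)\theta$, so that $\theta_0\ge\theta_1+\rho$. Fix $\e<\theta_0$. Put $m=\lfloor n^{1-\rho}\rfloor$ and $k=\lceil n/m\rceil\le2n^\rho$. Then
\begin{equation}\label{eq:sizes}
m^\theta\le A,\qquad kn^{\theta_1}\le2A,\qquad k\log n=o(A),\qquad n^{-\e}w_\theta(m)\to\infty .
\end{equation}
Let $X_l$ be the family of weights between times $(l-1)m$ and $lm$, translated by $-(l-1)m\de$. These \emph{slabs} are i.i.d.\ elements of a countable product $S$ of real lines. We regard a point of $S^k$ as an environment between times $0$ and $km$.

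By admissibility and Lemma~\ref{lem:diag}, there is $\delta_1>0$ such that the following hold with probability at least $1-e^{-n^{\delta_1}}$, for all times $0\le s\le s'\le n^{1+7\e}$ and all positions $|y|,|y'|\le n^2$:
\begin{enumerate}
\item[(a)] $G_{s,s+m}(y,y')\ge\max\{-n^{\theta_1},\ n^{-\e}p_\theta(m)|y'-y|-n^\e m^\theta\}$;
\item[(b)] $G_{s,s+m}(y,y')\le n^\e m^\theta$ if $|y'-y|\le n^{-\e}w_\theta(m)$;
\item[(c)] $G_{s,s'}(y,y)\le\max(n,s'-s)^{\theta_1}$.
\end{enumerate}
Fix $0<\delta<\min(\delta_1,\e)$.

\medskip\noindent\emph{The rare environments.}
Consider the set of $\omega\in S^k$ in which $G_{km}(z)\le2A$ and (a) holds for $s=0,m,\dots,(k-1)m$. The event $\{G_{t,km}(z,z)\le A\}$ is independent of $G_t(z)$, and it has probability at least $1/2$ by (c). So this set has measure at least $\frac12e^{-n^\delta}-e^{-n^{\delta_1}}$. Let $\cA$ be a compact subset of it with measure at least $\frac14e^{-n^\delta}$.

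For $\omega\in\cA$, take a skeleton $0=z_0,\dots,z_k=z$ at the times $0,m,\dots,km$. Let $c_i$ be the cost of its $i$th piece, which depends only on $\omega_i$, $z_{i-1}$ and $z_i$. We have $\sum c_i\le3A$ by \eqref{eq:skel}, and $c_i\ge-n^{\theta_1}$ by (a). With \eqref{eq:sizes}, this gives
\begin{equation}\label{eq:abs}
\sum_{i=1}^k|c_i|\le7A .
\end{equation}
Set $L=\lceil32n^{3\e}A/m^\theta\rceil$. The other half of (a) now yields
\[
|z_i-z_{i-1}|\le\frac{8n^{2\e}A}{p_\theta(m)}\le\frac L4\,n^{-\e}w_\theta(m).
\]
Divide the segment from $z_{i-1}$ to $z_i$ into $L$ equal parts and round the division points to $\Lambda$. This joins $z_{i-1}$ to $z_i$ by $L$ displacements, each of norm at most $n^{-\e}w_\theta(m)$.

\medskip\noindent\emph{The typical environment.}
Apply Lemma~\ref{lem:embed} with this $L$. By Markov's inequality,
\[
\Pro(J_\cA>n^\e)\le4e^{n^\delta}2^{-n^\e}.
\]
So with probability at least $1-e^{-n^\delta}$, the actual environment $X$ satisfies (b) and (c), and some $\omega\in\cA$ embeds in $X$ with at most $n^\e$ gaps. Since $Lm\le Cn^{1+4\e}$, the intervals $I_1,\dots,I_k$ together occupy a time of at most $4km+n^\e Lm\le N$.

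We travel through $X$, entering the slabs of $I_i$ at position $z_{i-1}$ and leaving them at position $z_i$, where $(z_i)$ is the skeleton of $\omega$. If $I_i$ is not a gap, one of its slabs equals $\omega_i$. We cross that slab from $z_{i-1}$ to $z_i$ at cost $c_i$. The stretches before and after it are crossed with no change of position, at total cost at most $2n^{\theta_1}$ by (c). If $I_i$ is a gap, we make one of the $L$ displacements above in each of its slabs. By (b) this costs at most $Ln^\e m^\theta\le33n^{4\e}A$. After $I_k$ we go from position $z$ to position $z$ at time $N$, using (c). By \eqref{eq:sub} and \eqref{eq:abs},
\[
G_N(z)\le7A+2kn^{\theta_1}+33n^{5\e}A+N^{\theta_1}\le n^{8\e}A .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:adm}}

Since $w_1(n)=nW(1,1)$, the bound \eqref{eq:crude} shows that $1$ is admissible. By the second part of \eqref{eq:w}, the admissible numbers form a closed subset of $(0,1]$. It therefore suffices to prove the following: if $\theta>\chi$ is admissible and $\theta_0$ is as in Lemma~\ref{lem:transfer}, then every $\theta'\in[\theta_0,\theta]$ is admissible. Fix such a $\theta'$ and a small $\e>0$, and take $\delta$ from that lemma. We prove \eqref{L} and \eqref{U} for $\theta'$, with $9\e$ in place of $\e$.

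\subsubsection{The lower bound}

Let $z$ have finite cost $G_n(z)$, and put $A=n^{-9\e}p_{\theta'}(n)|z|$. It is enough to show that $G_n(z)\ge A-2n^{\theta'}$ w.o.p., uniformly in $z$.

If $A<n^{\theta'}$, this follows from Lemma~\ref{lem:diag}. If $A>n^{\theta+\e}$, then \eqref{L} for $\theta$ and the inequality $p_\theta\ge p_{\theta'}$ give $G_n(z)\ge n^{8\e}A-A\ge A$ w.o.p.

In the remaining case we claim that $\Pro(G_n(z)\le A)<e^{-n^\delta}$. If not, Lemma~\ref{lem:transfer} with $N=\lceil n^{1+6\e}\rceil$ gives
\[
g(N,z)\le\E G_N(z)\le2n^{8\e}A .
\]
Then by \eqref{eq:W},
\[
|z|\le W(N,2n^{8\e}A)\le\frac{2n^{8\e}A}{n^{\theta'}}\,w_{\theta'}(n)=2n^{-\e}|z| .
\]
This is impossible, since $z\ne0$.

\subsubsection{The upper bound}

\emph{Step 1: cheap moves of every length have polynomial probability.}
Let $K'=K+2d+1$, with $K$ from Lemma~\ref{lem:alex}. We claim that for large $n$ and every $r\in[d,w_{\theta'}(n)/4]$ there are $t\le n$ and $x\in\Lambda$ with
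\begin{equation}\label{eq:move}
r\le|x|\le2r,\qquad\Pro\big(G_t(x)\le8n^{\theta'}\big)\ge n^{-K'}.
\end{equation}
Suppose this fails for some $r$. Consider all pairs of vertices of $[0,dn]^d$ with integer times in $[0,n]$. By a union bound and Lemma~\ref{lem:diag}, with probability at least $1-n^{-K}$ every such pair has cost at least $-n^{\theta'}$, and every such pair whose positions are at a distance in $[r,2r]$ has cost more than $8n^{\theta'}$. Assume this event.

Follow a path from $0$ to $n\de+z$. Place a mark at the first integer time when its position is at distance at least $r$ from the starting position, and repeat from that mark. The distance covered between marks is at most $r+d\le2r$. So the number $j\le n$ of marks satisfies $j\ge|z|/(2r)-1$. The paths with a given list of $j$ marks have free energy at least $nf(\de)+(8j-1)n^{\theta'}$, and there are at most $(dn+1)^{dj}$ such lists. Apply \eqref{eq:union}, first for fixed $j$ and then over $j$. Since $\log n=o(n^{\theta'})$, we get
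\[
G_n(z)\ge\Big(\frac{7|z|}{2r}-9\Big)n^{\theta'}\quad\text{for all }z\in\Lambda .
\]
By Lemma~\ref{lem:alex}, the same bound holds for $g(n,z)$ with $10$ in place of $9$. This gives $w_{\theta'}(n)\le22r/7<4r$, a contradiction.

\medskip\noindent\emph{Step 2: reaching a prescribed point.}
There is $c_0\in(0,1]$ such that for all $x,y\perp\de$, some permutation $\pi$ of the coordinates satisfies $y\cdot\pi x\ge c_0|x||y|$. Indeed, for unit vectors $x,y$, the numbers $y\cdot\pi x$ sum to zero, and they are not all zero because the vectors $\pi x$ span $\de^\perp$. Their maximum is thus positive, and compactness gives $c_0$.

Let $z\in\Lambda$ satisfy $|z|\le w_{\theta'}(n)/2$. We approach $z$ by successive moves. Let $y$ be the displacement that remains, initially $z$. As long as $r=c_0|y|/2\ge d$, take $x$ from \eqref{eq:move} and $\pi$ as above, and move by $\pi x$. Since $c_0|y|/2\le|x|\le c_0|y|$,
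\[
|y-\pi x|^2\le|y|^2-c_0|x||y|\le(1-c_0^2/2)|y|^2 .
\]
After at most $C\log n$ moves we have $|y|<2d/c_0$. A last move of duration $\lceil2d/c_0\rceil$ reaches $z$, and it costs at most $n^{\theta'}$ with probability at least $1/2$. The list of moves is deterministic and their costs are independent. Hence there is $t\le Cn\log n$ with
\begin{equation}\label{eq:target}
\Pro\big(G_t(z)\le Cn^{\theta'}\log n\big)\ge e^{-C(\log n)^2}.
\end{equation}

\medskip\noindent\emph{Step 3: amplification.}
Given a large $N$, choose $n$ with $n^{1+6\e}\le N\le n^{1+7\e}$, and let $n_1=\lfloor n^{1-\e}\rfloor$. If $|z|\le N^{-9\e}w_{\theta'}(N)$, then $|z|\le w_{\theta'}(n_1)/2$ by \eqref{eq:w}. By \eqref{eq:target} at scale $n_1$, the hypothesis of Lemma~\ref{lem:transfer} holds with $A=n^{\theta'}$. So $G_N(z)\le N^{\theta'+9\e}$ w.o.p. This proves \eqref{U} and completes the proof of Proposition~\ref{prop:adm}. \qed

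\section{Proof of $\chi\le\kappa\xi-(\kappa-1)$}\label{sec:lower}

Here we prove parts 2 and 3 of Theorem~\ref{thm:main}, and then the left inequality in \eqref{eq:sandwich}. We may assume $\e<1$. We write $G^{\cC}$ for the cost computed over paths whose vertices all lie in a set $\cC$.

\subsection{The case $\chi>0$}

Following Auffinger and Damron \cite{AD14,AD13}, we compare two disjoint parallel cylinders. We do so in many time blocks, which turns a lower bound on the variance into an event of overwhelming probability.

By Proposition~\ref{prop:adm}, $\chi$ is admissible, and $w=w_\chi$. Let $\rho=\chi\e/16$. For large $N$, put
\[
n=\lfloor N^{1-\rho}\rfloor,\quad k=\lfloor N/n\rfloor,\quad s=\lfloor N^{1-\e/2}\rfloor,\quad R=N^{-\e}w(N),\quad u=N^{\chi-4\rho},\quad r=N^{\chi-2\rho}.
\]
Then $k\sim N^\rho$, $s=o(n)$ and $ku=o(r)$. We consider only those $N$ for which
\begin{equation}\label{eq:goodscale}
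\sigma(n)\ge n^{\chi-\rho/8}.
\end{equation}
As $N$ varies, $n$ takes every large integer value. So \eqref{eq:goodscale} holds for infinitely many $N$, and for all large $N$ if \eqref{eq:chi} is a limit.

Let $\cC$ be the set of vertices within distance $R$ of $\R\de$. We may assume that $\cC$ contains a directed path from $0$ to $N\de$, since otherwise $\mu_N(D\le R)=0$. Choose $v\in\Lambda$ with $2R<|v|\le2R+2$. Then $\cC'=\cC+v$ is disjoint from $\cC$.

By \eqref{eq:w}, $s^{-4\rho}w(s)$ is at least $\frac12N^{\e/4}R$ and tends to infinity. Also $s^{\chi+4\rho}\le u$. So \eqref{U} and \eqref{L} at scale $s$ give, w.o.p.,
\begin{equation}\label{eq:short}
G_s(z)\ge-u\ \text{ for all }z,\qquad G_s(z)\le u\ \text{ for }|z|\le3R+2 .
\end{equation}
Let $t_i=in$ for $0\le i<k$, and $t_k=N$. For $1\le i\le k$ define
\[
X_i=G_{t_{i-1},t_i}(0,0),\qquad Y_i=\min_{y,y'}G^{\cC}_{t_{i-1}+s,\,t_i-s}(y,y'),
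\]
and define $Y_i'$ in the same way with $\cC'$. The variables $Y_i$ and $Y_i'$ are finite, independent and equal in law. The pairs $(X_i,Y_i)$, $i<k$, are i.i.d. By \eqref{eq:sub}, \eqref{eq:skel} and \eqref{eq:short}, w.o.p.
\begin{equation}\label{eq:compare}
X_i\le\min(Y_i,Y_i')+2u\ \text{ for all }i,\qquad G^{\cC}_N(0)\ge\sum_{i=1}^kY_i-3ku .
\end{equation}

Let $q=\Pro(Y_1>X_1+r)$. We show that $q$ is not too small, because otherwise $X_1$ would be close to two independent variables. Let $q'$ be $q$ plus the probability that \eqref{eq:compare} fails. Since $2u\le r$,
\[
\Pro(|X_1-Y_1|>r)\le q',\qquad\Pro(Y_1>Y_1'+2r)\le q'.
\]
By symmetry, $\Pro(|Y_1-Y_1'|>2r)\le2q'$. By independence, there is a number $a$ with $\Pro(|Y_1-a|>2r)\le2q'$, and then $\Pro(|X_1-a|>3r)\le3q'$. So $X_1$ and an independent copy $\widetilde X_1$ differ by more than $6r$ with probability at most $6q'$. As $|X_1|\le n^{\chi+\rho/8}$ w.o.p.,
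\[
\sigma(n)^2=\tfrac12\E(X_1-\widetilde X_1)^2\le18r^2+Cn^{2\chi+\rho/4}q+o(1).
\]
By \eqref{eq:goodscale}, $r=o(\sigma(n))$, and therefore $q\ge cN^{-\rho/2}$.

It follows that, with probability at least $1-\exp(-cN^{\rho/2})$, some $i<k$ has $Y_i>X_i+r$. Together with \eqref{eq:compare} and $G_N(0)\le\sum X_i$, this gives, w.o.p.,
\[
G^{\cC}_N(0)-G_N(0)\ge r-5ku\ge r/2 .
\]
On this event $\mu_N(D\le R)\le e^{-\beta r/2}$, which means $\mu_N(D\le R)=0$ if $\beta=\infty$. Part 2 of Theorem~\ref{thm:main} follows. \qed

\subsection{The case $\chi=0$}

As in \cite[Section~9]{Cha} and \cite{AD13}, we attract the path out of the cylinder by a local change of the environment.

We first check that $\Pro(G_L(0)<0)>0$ for some $L$. This holds with $L=1$ if $\tau_e$ is unbounded below, and also, by \eqref{eq:nondeg}, if $\beta=\infty$. In the remaining case, Jensen's inequality gives
\[
f(\de)\ge-\frac d\beta\log\big(d\,\E e^{-\beta\tau_e}\big).
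\]
By non-degeneracy there is $\ell$ with $\Pro(\tau_e\le\ell)>0$ and $e^{-\beta\ell}>\E e^{-\beta\tau_e}$. There are $d^{dL}e^{-O(\log L)}$ directed paths from $0$ to $L\de$. If all their edges have weight at most $\ell$, then $G_L(0)\le-cL+C\log L$, which is negative for large $L$. We may thus fix $L$ and $c_1>0$ with $\Pro(G_L(0)\le-c_1)\ge c_1$.

Given $\delta>0$, fix $0<\theta<\min(\e,\delta)/4$. This $\theta$ is admissible. Let $R=n^{-\e}w(n)$, and let $\cC$ be the set of vertices within distance $R$ of $\R\de$. Choose $z\in\Lambda$ with $R+dL<|z|\le R+dL+2$. Put
\[
j=\lceil n^{3\theta}\rceil,\qquad t_1=\lfloor n/2\rfloor,\qquad t_2=t_1+jL .
\]
For $n/3\le t\le n$, \eqref{eq:w} gives $t^{-\theta/2}w_\theta(t)\ge c\max(n^{\theta/2},n^{\e/2}R)\ge|z|$. So by \eqref{U}, \eqref{L} and $G^{\cC}\ge G$, the event
\[
E_1=\big\{G_{t_1}(z)\le n^{2\theta},\ G_{t_2,n}(z,0)\le n^{2\theta},\ G^{\cC}_n(0)\ge-n^{2\theta}\big\}
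\]
holds w.o.p. Let $E_2$ be the event that $G_{t_1+(i-1)L,\,t_1+iL}(z,z)\le-c_1$ for all $1\le i\le j$. It depends only on edges outside $\cC$ between times $t_1$ and $t_2$, so it is independent of $E_1$. Hence
\[
\Pro(E_1\cap E_2)\ge c_1^j/2\ge e^{-n^\delta}.
\]
On $E_1\cap E_2$ we have $G_n^{\cC}(0)-G_n(0)\ge c_1n^{3\theta}-3n^{2\theta}$, so $\mu_n(D\le R)\le1/2$ for large $n$. This proves part 3. \qed

\subsection{The left inequality in Theorem~\ref{thm:exp}}

Let $0<\kappa'<\kappa_-$. Then $g(1,z)\le|z|^{\kappa'}$ near $0$, so $W(1,b)\ge b^{1/\kappa'}$ for small $b$. For large $n$,
\[
w(n)=nW(1,n^{\chi-1})\ge n^{1-(1-\chi)/\kappa'}.
\]
Thus if $\zeta<1-(1-\chi)/\kappa_-$, there is $\e>0$ with $n^\zeta\le n^{-\e}w(n)$ for all large $n$. When $\chi>0$, part 2 of Theorem~\ref{thm:main} gives $\xa\ge\xb\ge\zeta$. When $\chi=0$, part 3 gives $\xa\ge\zeta$. \qed

\section{Proof of $\chi\ge\kappa\xi-(\kappa-1)$}\label{sec:upper}

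With Proposition~\ref{prop:adm} available, part 1 of Theorem~\ref{thm:main} follows from the argument of Newman and Piza \cite{NP}. We prove it with $4\e$ in place of $\e$, for small $\e$.

Let $\theta=\chi+\e$ and $R=n^{4\e}w(n)\ge n^{3\e}w_\theta(n)$. A path with $D>R$ visits a vertex $t\de+z$, with $t$ an integer and $z\in\Lambda$, such that $|z|\ge R-d\ge R/2$. By \eqref{eq:unif}, w.o.p.\ all such $t$ and $z$ satisfy
\[
G_t(z)+G_{t,n}(z,0)-G_n(0)\ge n^{\theta+2\e}-3n^{\theta+\e}\ge n^\theta .
\]
The $\mu_n$-probability of visiting $t\de+z$ is then at most $e^{-\beta n^\theta}$, and it is zero if $\beta=\infty$. Summing over the at most $(n+1)^d$ vertices proves part 1.

If $\kappa_+=\infty$, the right inequality in \eqref{eq:sandwich} is the trivial bound $\xa\le1$. Otherwise let $\kappa''>\kappa_+$. Then $g(1,z)\ge|z|^{\kappa''}$ near $0$. By monotonicity along rays, $W(1,b)\le b^{1/\kappa''}$ for small $b$, so $w(n)\le n^{1-(1-\chi)/\kappa''}$ for large $n$. Part 1 and Markov's inequality give $\xb\le\xa\le1-(1-\chi)/\kappa''$. Letting $\kappa''\downarrow\kappa_+$ completes the proof of Theorem~\ref{thm:exp}. \qed

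\appendix

\section{Proof of \eqref{eq:nonrandom} and Corollary~\ref{cor:plane}}\label{app:mean}

\subsection{Non-random fluctuations}

Let $h_n=\E G_n(0)\ge0$. By \eqref{eq:conc}, $h_n\le n^{\chi+o(1)}$. It remains to prove the lower bound, and we may assume $\chi>0$. The idea of bounding $h_n$ from below through the fluctuations of a sum of independent copies is due to Auffinger, Damron and Hanson \cite{ADH}.

Fix $0<\eta<\chi/30$, and take a large $n$ with $\sigma(n)\ge n^{\chi-\eta}$. Let $\cC$ be the set of vertices within distance $R=n^\eta w(n)$ of $\R\de$, and let $Y=G_n^{\cC}(0)$. By part 1 of Theorem~\ref{thm:main}, $0\le Y-G_n(0)\le1$ w.o.p. Hence
\[
\E Y\le h_n+2,\qquad\Var Y\ge cn^{2\chi-2\eta},\qquad\E Y^4\le Cn^{4\chi+4\eta}.
\]
Choose $v\in\Lambda$ with $2R<|v|\le2R+2$. Put $k=\lceil n^{24\eta}\rceil$ and $s=\lceil n^{1+4\eta/\chi}\rceil\le n^2$. Define
\[
T=\sum_{i=1}^kG^{\cC}_{s+(i-1)n,\,s+in}(0,0),\qquad T'=\sum_{i=1}^kG^{\cC+v}_{s+(i-1)n,\,s+in}(v,v).
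\]
The $2k$ summands are independent copies of $Y$. By H\"older's inequality,
\[
\E|T-T'|\ge\frac{(\E(T-T')^2)^{3/2}}{(\E(T-T')^4)^{1/2}}\ge c\sqrt k\,n^{\chi-5\eta}\ge cn^{\chi+7\eta}.
\]
By \eqref{eq:w}, $s^{-\eta}w(s)\ge n^{2\eta}w(n)\ge|v|$. Since $\chi$ is admissible, $\E|G_s(z)|\le2s^{\chi+\eta}\le Cn^{\chi+6\eta}$ for $z\in\{0,\pm v\}$. We can travel from $0$ to $(kn+2s)\de$ along either cylinder, so
\[
0\le\E G_{kn+2s}(0)\le\E\min(T,T')+Cn^{\chi+6\eta}\le k(h_n+2)-cn^{\chi+7\eta}+Cn^{\chi+6\eta}.
\]
Thus $h_n+2\ge cn^{\chi-17\eta}$ for infinitely many $n$. Letting $\eta\to0$ proves \eqref{eq:nonrandom}. \qed

\subsection{The planar lower bound}

We use the inequality $2\chi\ge1-\xb$, which is of the type found by Wehr and Aizenman \cite{WA}. For completeness, here is a proof for our definitions.

Choose $0\le x_1<x_2$ with $\Pro(\tau_e\le x_1)>0$ and $\Pro(\tau_e\ge x_2)>0$. Fix an edge $e$, and regard $F(0,n\de)$ as a function of $\tau_e=x$ with the other weights frozen. Its derivative is the value $m(x)$ of $\mu_n(e\in\gamma)$ in that environment. For $0\le x\le x_2$ we have $m(x)\ge e^{-\beta x_2}m(0)\ge e^{-\beta x_2}m(\tau_e)$. So $\E[F(0,n\de)\mid\tau_e=x]$ is nondecreasing in $x$, and it grows by at least $c\,\E\mu_n(e\in\gamma)$ between $x_1$ and $x_2$. By orthogonality,
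\[
\sigma(n)^2\ge\sum_e\Var\E[F(0,n\de)\mid\tau_e]\ge c\sum_e\big(\E\mu_n(e\in\gamma)\big)^2 .
\]
Let $\zeta>\xb$. At most $Cn^{1+\zeta}$ edges of $[0,n]^2$ lie within distance $n^\zeta$ of $\R\de$, and the sum of $\E\mu_n(e\in\gamma)$ over them is at least $n$ for large $n$. The Cauchy--Schwarz inequality gives $\sigma(n)^2\ge cn^{1-\zeta}$. With Theorem~\ref{thm:exp},
\[
2\chi\ge1-\xb\ge1-\xa\ge(1-\chi)/\kappa_+ ,
\]
that is, $\chi\ge1/(2\kappa_++1)$. If $\kappa_\pm=2$, then $\chi>0$, and the remaining claims follow from Theorem~\ref{thm:exp}. \qed

\section{From a finite scale to the limiting free energy}\label{app:alex}

Lemma~\ref{lem:alex} is a version of Alexander's skeleton method \cite{Ale97}. To control the rare pieces where its hypothesis fails, we use a bound of Martin \cite[Lemma~3.5(i)]{Mar}. It states that there is $C=C(d)$ such that, for i.i.d.\ nonnegative variables $(V_u)_{u\in\Z^d}$ and $x\in\Z^d_+$,
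\begin{equation}\label{eq:martin}
\E\max_{\gamma:0\to x}\sum_{u\in\gamma,\,u\ne x}V_u\le C|x|_1\int_0^\infty\Pro(V_0>s)^{1/d}\,ds ,
\end{equation}
the maximum being over directed paths.

\begin{proof}[Proof of Lemma~\ref{lem:alex}]
Take $K=2d(d+5)$. For $u\in\Z^d$ let
\[
V_u=\max_{z\in\Lambda}\big(\lambda|z|+B-F(u,u+n\de+z)+nf(\de)\big)_+ .
\]
Then $\Pro(V_u>0)\le n^{-K}$ and $\|V_u\|_{4d}\le Cn^3$. By Markov's inequality,
\[
\int_0^\infty\Pro(V_0>s)^{1/d}\,ds\le n^{-K/(2d)}\int_0^\infty\min\big(1,Cn^6s^{-2}\big)\,ds\le Cn^{-d-2}.
\]
The variable $V_u$ depends only on the edges of $u+[0,dn]^d$. So the $V_u$ are i.i.d.\ within each of the $(dn+1)^d$ residue classes modulo $dn+1$. Apply \eqref{eq:martin} to each class, after filling the other vertices with independent copies, and add the results. For $|x|_1=dkn$ and $n$ large, this gives
\[
\E\max_{\gamma:0\to x}\sum_{u\in\gamma,\,u\ne x}V_u\le Cn^d\cdot kn\cdot n^{-d-2}\le k .
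\]

Now let $z\perp\de$ be rational with $n\de+z\in\R^d_+$, and let $k$ be such that $kz\in\Lambda$. Take a skeleton $(z_i)$ for $G_{kn}(kz)$ at the times $0,n,\dots,kn$. Its vertices lie on a directed path, and its $i$th piece costs at least
\[
\lambda|z_i-z_{i-1}|+B-V_{(i-1)n\de+z_{i-1}} .
\]
By \eqref{eq:skel} and the triangle inequality,
\[
\E G_{kn}(kz)\ge k\big(\lambda|z|+B-1-C\log n\big).
\]
Dividing by $k$ and letting $k\to\infty$ proves the lemma for rational $z$. The convex function $g(n,\cdot)$ is continuous in the relative interior of its domain, so the bound holds there. It extends to the boundary by monotonicity along rays.
\end{proof}

\end{document}
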